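\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\rank}{\mathrm{rank}}

\begin{document}
\title{A $(5/2+\eps)$-Approximation for Matroid Median}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic $(5/2+\eps)$-approximation for matroid median, the generalization of $k$-median in which the open facilities must form an independent set of a matroid. The best previous factor was $7.081$, due to Krishnaswamy, Li and Sandeep~\cite{KLS18}. Our guarantee allows opening costs and holds against the natural linear program, whose integrality gap is therefore between $2$ and $5/2$.

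The algorithm solves no linear program. It is a single-swap local search that is steered by critical balls, similar to those used by Mahabadi and Vakilian~\cite{MV20} for individually fair clustering. Here, the mass that a ball must contain is a price, and it rises as facilities compete for a place in the matroid. The same method gives a factor of $6+4\sqrt2+\eps$ for matroid means, and $2+\sqrt5+\eps$ for the $\ell_p$ norm cost.
\end{abstract}

\section{Introduction}\label{sec:intro}

In many applications of clustering, the centers are not interchangeable. A content provider may own a limited number of servers of each type, and a summary of a data set may be allowed only a limited number of representatives from each group. The {\em matroid median} problem, introduced by~\cite{KKN11} following~\cite{HKK12}, captures such requirements. We are given clients and facilities in a metric space, together with a matroid on the facilities. The goal is to open an independent set of facilities that minimizes the opening costs plus the total distance from the clients to the open facilities. With a uniform matroid and no opening costs, this is $k$-median. The problem also contains mobile facility location and data placement~\cite{Swa16}, and it is a subroutine in algorithms for fair clustering~\cite{VY22}.

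The first approximation factor for matroid median was $16$~\cite{KKN11}. It was lowered to $9$~\cite{CL12}, to $8$~\cite{Swa16}, and in 2018 to $7.081$~\cite{KLS18}, which to our knowledge is still the best polynomial time guarantee. All four algorithms round a linear program.

Much smaller factors are known for $k$-median, but the two methods behind them have not carried over. Local search gives $3+\eps$ for $k$-median~\cite{AGK04}. Under a partition matroid, however, its local optima can be arbitrarily bad for every fixed swap size~\cite{KKN11}. Lagrangian methods~\cite{JV01,JMS02,LS16,CGL25} tune a single multiplier for the constraint on the number of centers, whereas a matroid has many constraints that must all be met exactly. In particular, it has been open whether matroid median admits the factor $3+\eps$ that has been known for $k$-median for over twenty years.

\subsection{Our Contribution}
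We answer this question positively, with a factor below $3$. Let $n$ be the number of clients and facilities, let $k$ be the rank of the matroid, and let $\lp$ be the optimal value of the natural relaxation (see Section~\ref{sec:prelim}).

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, a deterministic algorithm finds a solution of matroid median of cost at most $(5/2+\eps)\cdot\lp$. It uses $\widetilde O(k^2n^2/\eps)$ arithmetic operations and independence queries, where $\widetilde O$ hides logarithms of $n$ and of the input numbers. Moreover, the integrality gap of the relaxation is at most $5/2$.
\end{theorem}

We remark that the bound on the integrality gap appears to be new even for $k$-median. There, the best bounds we know of are $3$~\cite{ARS03}, and $3.25$ with a polynomial time rounding~\cite{CL12}. We do not determine the optimal constants. The known lower bounds, both inherited from $k$-median, are $2$ for the gap and $1+2/e$ for approximation~\cite{JMS02}.

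In Section~\ref{sec:applications}, we derive the factor $5/2+\eps$ for mobile facility location and for data placement. In Appendix~\ref{sec:general}, we treat the sum of $p$-th powers of distances. We obtain $6+4\sqrt2+\eps\approx 11.66$ for $p=2$, and $(2+\sqrt5)^p+\eps$ in general. For comparison, the rounding of~\cite{KLS18} loses a factor of more than $50$ for $p=2$, and~\cite{VY22} gives $16^p$.

\paragraph{Techniques.} Our algorithm resembles that of Mahabadi and Vakilian~\cite{MV20}, who run local search under a fairness constraint. Following~\cite{CDG06,CMM10,JKL20}, they give each point the radius at which its ball reaches a quota of $n/k$ points, and they select {\em critical balls} in order of increasing radius. They then allow only those swaps that keep the solution feasible.

Our search has analogues of both devices, but we recompute the critical ball after every swap and let it dictate the next one. The quota of a facility reflects the price of the cheapest open facility that it could replace. The facility that meets its quota at the smallest radius is swapped in, {\em even if this increases the cost}. Prices never decrease, so the search cannot cycle. In the end they serve as Lagrange multipliers for all the matroid constraints at once.

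Several ingredients come from earlier work. The way clients contribute to a ball follows the greedy algorithm of Jain, Mahdian and Saberi~\cite{JMS02} and the radii of Mettu and Plaxton~\cite{MP03}. Scaled distances in such contributions appear in~\cite{CCG25}. Raising prices by a small increment is the principle of the auction algorithm~\cite{Ber88}. Recording the value of an element when it enters, and evicting the least valuable element of a circuit, is used in streaming submodular maximization~\cite{CK15}. The main new step is Lemma~\ref{lem:bounded}, a dual fitting argument that remains valid when facilities are closed along the way.

\subsection{Other Related Work}
For $k$-median, the factor $2+\eps$ was obtained in~\cite{CGL25} and, by a different method, in~\cite{BGH26}. Recent preprints give a factor below $2$~\cite{BCF26} and the optimal $1+2/e+\eps$~\cite{OAI26}. These results concern the cardinality constraint. For a partition matroid with two parts, local search has a tight factor of $5+\eps$~\cite{FZ16}.

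\section{Preliminaries}\label{sec:prelim}
An instance consists of nonempty sets $C$ of clients and $F$ of facilities, and a metric $d$ on $C\cup F$ in which distinct points may be at distance zero. Each client $j$ has a weight $w_j>0$, and each facility $i$ has an opening cost $f_i\ge0$. By scaling, all these numbers are integers. A matroid on $F$ of rank $k\geq 1$ is given by an independence oracle. We delete its loops, since they can never be opened. The task is to find an independent set $S$ that minimizes
\[
\cost(S)=f(S)+\sum_{j\in C}w_j\, d(j,S),
\]
where $f(S)=\sum_{s\in S}f_s$, $d(x,S)=\min_{s\in S}d(x,s)$ and $d(x,\emptyset)=\infty$. We write $\opt$ for the minimum, and $z^+=\max\{z,0\}$. The natural relaxation, whose value is $\lp\le\opt$, is
\begin{align*}
\text{minimize}\quad &\sum_{i\in F} f_iy_i+\sum_{i\in F}\sum_{j\in C}w_j\,d(i,j)\,x_{ij}\\
\text{subject to}\quad &\sum_{i\in F}x_{ij}=1\ \ \forall j,\qquad 0\le x_{ij}\le y_i\ \ \forall i,j,\qquad \sum_{i\in A}y_i\le\rank(A)\ \ \forall A\subseteq F.
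\end{align*}

We use the following standard facts. Let $S$ be independent and $i\in\spn(S)\setminus S$. Then $S+i$ contains a unique circuit $Z$. The set $S+i-s$ is independent for each $s\in Z$, and a subset of $S$ spans $i$ if and only if it contains $Z-i$.

\begin{definition}[values and prices]\label{def:price}
A {\em valued solution} is an independent set $S$ with a value $v(s)>0$ for each $s\in S$. Let $v(S)=\sum_{s\in S}v(s)$ and $S_{\ge\theta}=\{s\in S: v(s)\ge\theta\}$. The {\em price} of a facility $i\in\spn(S)$ is $\pi(i)=\max\{\theta: i\in\spn(S_{\ge\theta})\}$. Every other facility has price $\pi(i)=0$.
\end{definition}

By the facts above, the price of $i\in\spn(S)\setminus S$ is the smallest value on $Z-i$. Next, we fix an increment $\eta>0$ and define our version of critical balls.

\begin{definition}[critical ball]\label{def:critical}
Given a valued solution, the {\em quota} of a facility $i$ is $q(i)=f_i+\pi(i)+\eta$. Its {\em radius} is
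\[
r(i)=\min\Big\{r\ge0:\ \sum_{j\in C}w_j\big(\min\{r,d(j,S)\}-2d(i,j)\big)^+\ \ge\ q(i)\Big\},
\]
or $\infty$ if there is no such $r$. Only the clients within distance $r/2$ of $i$ contribute to this sum. Let $r^*=\min_{i\in F}r(i)$. If $r(i)=r^*<\infty$, we call the ball of radius $r^*/2$ around $i$ {\em critical}.
\end{definition}

\begin{definition}[reach and bids]
The {\em reach} of a point $x\in C\cup F$ is $t(x)=\min\{r^*,d(x,S)\}$. The {\em bid} of a client $j$ for a facility $i$ is $b(i,j)=(t(j)-2d(i,j))^+$.
\end{definition}

\begin{claim}\label{clm:critical}
Every valued solution has the following properties.
\begin{enumerate}
\item[C-1] The reach is finite, and $|t(x)-t(x')|\le d(x,x')$ for all points $x,x'$.
\item[C-2] For every facility $i$, we have $\sum_j w_j\,b(i,j)\le q(i)$.
\item[C-3] If $i$ is the center of a critical ball, then $\sum_j w_j\,b(i,j)=q(i)$ and $i\notin S$.
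\end{enumerate}
\end{claim}
\begin{proof}
If $S=\emptyset$, the sum in Definition~\ref{def:critical} is unbounded in $r$, so $t$ is the finite constant $r^*$. Otherwise $d(\cdot,S)$ is finite and $1$-Lipschitz, and so is its minimum with $r^*$. This proves C-1.

The sum in Definition~\ref{def:critical} is continuous and nondecreasing in $r$, and it is zero at $r=0$. Hence it is at most $q(i)$ for $r\le r(i)$, and it equals $q(i)$ at $r(i)$ when $r(i)$ is finite. This gives C-2 and the equality in C-3. Finally, all bids for a facility $i\in S$ are zero because $t(j)\le d(i,j)$, while $q(i)>0$.
\end{proof}

\section{High Level Description of Our Algorithm}\label{sec:algorithm}

\subsection{Initialization and Local Search Update}
We start from the empty solution. In each iteration, we open the center $i$ of a critical ball and give it the value $\pi(i)+\eta$. If this creates a circuit, we close the least valuable of the other facilities on it. We call the update a {\em swap} whether or not a facility is closed. The search ends when no facility can meet its quota at any radius. See Algorithm~\ref{alg:search}.

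\begin{algorithm}[!h]
\caption{local search with rising quotas}\label{alg:search}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} an instance of matroid median, increment $\eta>0$
\STATE $S\leftarrow\emptyset$
\LOOP
\STATE compute the price $\pi(i)$ and the radius $r(i)$ of every $i\in F$
\STATE $i\leftarrow$ a facility of smallest radius
\STATE {\bfseries if} $r(i)=\infty$ {\bfseries then return} $S$
\IF{$S+i$ contains a circuit $Z$}
\STATE remove from $S$ a facility of smallest value in $Z-i$
\ENDIF
\STATE $S\leftarrow S+i$ and $v(i)\leftarrow\pi(i)+\eta$, using the price computed in line 4
\ENDLOOP
\end{algorithmic}
\end{algorithm}

An iteration takes $O(nk)$ independence queries to find the prices. For each facility, the sum in Definition~\ref{def:critical} is piecewise linear in $r$ with $O(n)$ breakpoints, so all radii can be found by sorting in $O(n^2\log n)$ operations. Every value is an integer multiple of $\eta$.

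\subsection{Outline of the Analysis}
By C-3, the bids for a facility pay for its opening cost and its value at the moment it is opened. We charge each client its distance to the solution, plus its payments to the facilities that are {\em still open}. The total charge is then $\cost(S)+v(S)$.

We show that the clients served by an optimal facility $i$ are charged at most $q(i)$ plus $5/2$ times their connection cost. The prices of the optimal facilities add up to at most $v(S)$, so the values cancel. What remains is $\cost(S)\le\frac52\opt+k\eta$.

\section{Handling the Matroid Constraint}\label{sec:matroid}
The matroid enters the analysis only through the two lemmas of this section. The first shows that swaps make progress.

\begin{lemma}\label{lem:swap}
A swap keeps $S$ independent, increases $v(S)$ by exactly $\eta$, and does not decrease any price.
\end{lemma}
\begin{proof}
Let $i$ be the opened facility. If $S+i$ is independent, then $\pi(i)=0$, and all three statements are immediate. Otherwise, let $Z$ be the circuit and let $s\in Z-i$ be the closed facility. The new solution $S'=S+i-s$ is independent, and $v(i)=\pi(i)+\eta=v(s)+\eta$.

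For the prices, it suffices to show that $\spn(S_{\ge\theta})\subseteq\spn(S'_{\ge\theta})$ for every $\theta$. If $\theta>v(s)$, then $S_{\ge\theta}\subseteq S'_{\ge\theta}$. If $\theta\le v(s)$, then $S'_{\ge\theta}=S_{\ge\theta}+i-s$. This set contains $Z-s$, so it spans $s$.
\end{proof}

The second lemma shows that no fractional solution is more expensive than the current one.

\begin{lemma}\label{lem:prices}
For every valued solution and every feasible point $(x,y)$ of the relaxation, $\sum_{i\in F}y_i\,\pi(i)\le v(S)$.
\end{lemma}
\begin{proof}
For $\theta>0$, the facilities of price at least $\theta$ form the set $\spn(S_{\ge\theta})$, whose rank is $|S_{\ge\theta}|$. Therefore,
\[
\sum_{i\in F}y_i\,\pi(i)=\int_0^\infty\sum_{i\in\spn(S_{\ge\theta})}y_i\ d\theta\ \le\ \int_0^\infty|S_{\ge\theta}|\ d\theta=v(S).\qedhere
\]
\end{proof}

\section{Analysis of Local Search for Matroid Median}\label{sec:analysis}
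We first define the two objects used in the proof. In Section~\ref{sec:from-charges}, we show that bounded charges imply both the cost guarantee and the running time. In Section~\ref{sec:charges}, we bound the charges using a covering, which we then construct in Section~\ref{sec:covering}.

\subsection{Bounded Charges and Coverings}
A superscript $\tau$ refers to the state at the start of iteration $\tau$, as in $S^\tau,\pi^\tau,q^\tau,t^\tau,b^\tau$. Fix an iteration $T$, not necessarily the last one. For $s\in S^T$, let $\tau(s)<T$ be the most recent iteration in which $s$ was opened. Thus $s\in S^\tau$ whenever $\tau(s)<\tau\le T$.

\begin{definition}[$\Gamma$-bounded charges]\label{def:charges}
The {\em payment} of a client $j$ to $s\in S^T$ is $b^{\tau(s)}(s,j)$. The {\em charge} of $j$ at iteration $T$ is
\[
c_j=t^T(j)+\sum_{s\in S^T}b^{\tau(s)}(s,j).
\]
The charges are {\em $\Gamma$-bounded} if $\sum_{j\in C}w_j\big(c_j-\Gamma\, d(i,j)\big)^+\le q^T(i)$ for every $i\in F$.
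\end{definition}

To bound the charges for a facility, we will average Property C-2 over several earlier iterations. The next definition states what we need from the coefficients of this average.

\begin{definition}[covering]\label{def:covering}
A {\em covering} of a sequence $e_1>\dots>e_L>e_{L+1}=0$, where $L\ge1$, is a list of numbers $\lambda_1,\dots,\lambda_L\ge0$ with the following properties.
\begin{enumerate}
\item[D-1] $\lambda_1+\dots+\lambda_L=1$.
\item[D-2] For every $g\in\{1,\dots,L\}$ and every $z\in[0,e_g]$,
\[
e_g-\max\{e_{g+1},z\}-\frac z2\ \le\ \lambda_g(e_g-z)+\sum_{h=1}^{g-1}\lambda_h(e_h-3z)^+ .
\]
\end{enumerate}
\end{definition}

\subsection{From Bounded Charges to the Cost Guarantee}\label{sec:from-charges}

\begin{lemma}\label{lem:run}
Let $\Gamma\ge1$, and suppose that the charges are $\Gamma$-bounded at every iteration. Then Algorithm~\ref{alg:search} stops after at most $\Gamma k\cdot\lp/\eta+k^2$ swaps, and its output satisfies $\cost(S)\le\Gamma\cdot\lp+k\eta$.
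\end{lemma}
\begin{proof}
Fix an iteration $T$ and an optimal solution $(x,y)$ of the relaxation. By C-3, the weighted payments to a facility $s\in S^T$ add up to $q^{\tau(s)}(s)=f_s+v(s)$. Hence,
\begin{align*}
&f(S^T)+v(S^T)+\sum_j w_j\,t^T(j)\ =\ \sum_j w_jc_j\ =\ \sum_{i,j}w_jc_j\,x_{ij}\\
&\quad\le\Gamma\sum_{i,j}w_jd(i,j)x_{ij}+\sum_i y_i\sum_j w_j\big(c_j-\Gamma d(i,j)\big)^+ &&\rhd\ 0\le x_{ij}\le y_i\\
&\quad\le\Gamma\sum_{i,j}w_jd(i,j)x_{ij}+\sum_i y_i\big(f_i+\pi^T(i)+\eta\big) &&\rhd\ \text{bounded charges}\\
&\quad\le\Gamma\cdot\lp+v(S^T)+k\eta. &&\rhd\ \text{Lemma~\ref{lem:prices}, }\textstyle\sum_i y_i\le k
\end{align*}
Cancelling $v(S^T)$ and writing $U=\Gamma\cdot\lp+k\eta$, we get
\begin{equation}\label{eq:invariant}
f(S^T)+\sum_j w_j\,t^T(j)\le U .
\end{equation}

A bid never exceeds the reach of its client. So by C-3 and Eq.~\eqref{eq:invariant}, every facility receives a value of at most $U$ when it is opened, and $v(S)\le kU$ at all times. By Lemma~\ref{lem:swap}, there are at most $kU/\eta$ swaps. In the last iteration $r^*=\infty$, so $t^T(j)=d(j,S^T)$, and the left side of Eq.~\eqref{eq:invariant} is the cost of the output.
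\end{proof}

A suitable increment can be found without knowing $\lp$.

\begin{lemma}\label{lem:increment}
Suppose that the hypothesis of Lemma~\ref{lem:run} holds for every $\eta>0$. Then $\opt\le\Gamma\cdot\lp$. Moreover, for $\eps\in(0,1)$, we can find a solution of cost at most $(\Gamma+\eps)\cdot\lp$ by $O(\log(2+\Gamma\cdot\lp))$ runs of Algorithm~\ref{alg:search}, each with $O(\Gamma k^2/\eps)$ iterations.
\end{lemma}
\begin{proof}
Letting $\eta\to0$ in Lemma~\ref{lem:run} gives the first statement. Since $\opt\ge\lp$ is an integer, it follows that either $\lp=0$ or $\lp\ge1/\Gamma$.

Run the algorithm with $\eta=\eps/(\Gamma k)$. Whenever a run exceeds $2\Gamma k^2/\eps+k^2$ swaps, abort it, double $\eta$, and start again. By Lemma~\ref{lem:run}, an aborted run has $k\eta<\eps\cdot\lp/2$. This bounds the number of runs. It also shows that the final run has $k\eta<\eps\cdot\lp$, unless it is the first run.

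The first run has $k\eta=\eps/\Gamma$, which is at most $\eps\cdot\lp$ if $\lp>0$. If $\lp=0$, its output has an integer cost smaller than $1$, so the cost is zero.
\end{proof}

\subsection{Bounding the Charges}\label{sec:charges}
We first bound the charge of a single client. Because a bid subtracts {\em twice} the distance, a client that pays for a distant facility is charged well below its reach. On the other hand, a client that pays for a nearby facility has a small reach from then on.

\begin{claim}\label{clm:client}
For every client $j$, there are an iteration $\tau_j\le T$ and a number $\ell_j\ge0$ such that
\begin{enumerate}
\item[E-1] $c_j\le t^{\tau_j}(j)-\ell_j$, and
\item[E-2] $t^\tau(j)\le\ell_j$ whenever $\tau_j<\tau\le T$.
\end{enumerate}
\end{claim}
\begin{proof}
If $j$ makes no positive payment, take $\tau_j=T$ and $\ell_j=0$. Otherwise, let $s_1,\dots,s_m$ be the facilities of $S^T$ that receive a positive payment from $j$, ordered so that $\tau(s_1)<\dots<\tau(s_m)$. Take $\tau_j=\tau(s_1)$ and $\ell_j=d(j,s_1)$. Property E-2 holds because $s_1$ stays open until $T$.

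The payment to $s_1$ is $t^{\tau_j}(j)-2\ell_j$. For $a\ge2$, the facility $s_{a-1}$ is open at the start of iteration $\tau(s_a)$, so the payment to $s_a$ is at most $d(j,s_{a-1})-d(j,s_a)$. Also, $t^T(j)\le d(j,s_m)$. Adding these bounds gives $c_j\le t^{\tau_j}(j)-2\ell_j+d(j,s_1)$, which is E-1.
\end{proof}

\begin{lemma}[$5/2$-bounded charges]\label{lem:bounded}
For every $\eta>0$ and every iteration $T$, the charges are $5/2$-bounded.
\end{lemma}
\begin{proof}
Fix a facility $i$ and consider its own reach over time, $t^1(i),\dots,t^T(i)$. Let
\[
m_\tau=\max\{t^\sigma(i):\tau<\sigma\le T\}\ \text{ for }\tau<T,\qquad m_T=0 .
\]
Call an iteration $\tau\le T$ a {\em record} if $t^\tau(i)>m_\tau$. Let $\sigma_1<\dots<\sigma_L$ be the records, and put $e_g=t^{\sigma_g}(i)$ and $e_{L+1}=0$. The last occurrence of a positive maximum in any suffix is a record. Hence $e_1>\dots>e_L>0$, and $m_{\sigma_g}=e_{g+1}$ for each $g$. If $L\ge1$, let $\lambda_1,\dots,\lambda_L$ be a covering of this sequence, which exists by Lemma~\ref{lem:covering} below. We claim that every client $j$ satisfies
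\begin{equation}\label{eq:client}
\Big(c_j-\frac52\,d(i,j)\Big)^+\ \le\ \sum_{h=1}^L\lambda_h\, b^{\sigma_h}(i,j).
\end{equation}
This implies the lemma. Indeed, by C-2, D-1 and the monotonicity of prices (Lemma~\ref{lem:swap}),
\[
\sum_j w_j\Big(c_j-\frac52\,d(i,j)\Big)^+\le\sum_{h=1}^L\lambda_h\, q^{\sigma_h}(i)\le q^T(i).
\]

It remains to prove Eq.~\eqref{eq:client}. Write $z=d(i,j)$, $\tau=\tau_j$ and $\beta=t^\tau(j)-2z$. We may assume that $c_j>\frac52z$. By C-1, we have $\beta\le t^\tau(i)-z$. By E-2 and C-1, we have $\ell_j\ge t^\sigma(i)-z$ whenever $\tau<\sigma\le T$, so $\ell_j\ge(m_\tau-z)^+$. Now E-1 gives
\begin{equation}\label{eq:excess}
0<c_j-\frac52z\ \le\ \beta-(m_\tau-z)^+-\frac z2\ \le\ t^\tau(i)-\max\{m_\tau,z\}-\frac z2 .
\end{equation}
It follows that $\tau$ is a record, say $\tau=\sigma_g$, and that $z<e_g$. We split $\beta$ into $\lambda_g\beta+(1-\lambda_g)\beta$ and apply $\beta\le e_g-z$ to the second part only:
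\begin{align*}
c_j-\frac52z
&\le\lambda_g\beta+(1-\lambda_g)(e_g-z)-(e_{g+1}-z)^+-\frac z2 &&\rhd\ \text{Eq.~\eqref{eq:excess}}\\
&=\lambda_g\beta+\Big(e_g-\max\{e_{g+1},z\}-\frac z2\Big)-\lambda_g(e_g-z)\\
&\le\lambda_g\beta+\sum_{h=1}^{g-1}\lambda_h(e_h-3z)^+. &&\rhd\ \text{Property D-2}
\end{align*}
By definition, $\beta\le b^{\sigma_g}(i,j)$. By C-1, $t^{\sigma_h}(j)\ge e_h-z$, and so $(e_h-3z)^+\le b^{\sigma_h}(i,j)$. This proves Eq.~\eqref{eq:client}.
\end{proof}

\subsection{Construction of the Covering}\label{sec:covering}

\begin{lemma}\label{lem:covering}
Every sequence $e_1>\dots>e_L>e_{L+1}=0$ with $L\ge1$ has a covering.
\end{lemma}
\begin{proof}
Put $e_0=e_1$ and $\mu_0=1/4$. For $g=1,\dots,L$ in turn, let $W_g=\mu_0+\dots+\mu_{g-1}$, and let $\mu_g$ be the largest number in $[0,1-W_g]$ such that
\begin{equation}\label{eq:mu}
\mu_g\,(3e_{g+1}-e_g)\le 3W_g\,(e_g-e_{g+1}).
\end{equation}
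This is well defined because $0$ satisfies Eq.~\eqref{eq:mu}, and we have $1/4\le W_g\le1$ throughout. We set $\lambda_1=\mu_0+\mu_1$, and $\lambda_g=\mu_g$ for $g\ge2$. Since $e_{L+1}=0$, we have $\mu_L=1-W_L$, so D-1 holds.

Let $H_g(z)=\sum_{h=0}^{g-1}\mu_h(e_h-3z)^+$. We will show that for all $g\in\{1,\dots,L\}$ and $z\in[0,e_g]$,
\begin{equation}\label{eq:goal}
e_g-\max\{e_{g+1},z\}-\frac z2\ \le\ \mu_g(e_g-z)+H_g(z).
\end{equation}
For $g\ge2$ this is exactly D-2. For $g=1$ it implies D-2, because $H_1(z)\le\mu_0(e_1-z)$.

\paragraph{Step 1: a linear lower bound on $H_g$.} We prove by induction on $g$ that for all $z\ge0$,
\begin{equation}\label{eq:H}
H_g(z)\ge W_g(e_g-z)-\frac z2 .
\end{equation}
For $g=1$, the right side equals $(e_1-3z)/4$, which is at most $H_1(z)$. For the inductive step,
\begin{align*}
H_{g+1}(z)&\ge W_g(e_g-z)-\frac z2+\mu_g\Big(\frac{e_g}3-z\Big) &&\rhd\ a^+\ge a/3\text{ for all real }a\\
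&\ge (W_g+\mu_g)(e_{g+1}-z)-\frac z2. &&\rhd\ \text{Eq.~\eqref{eq:mu}}
\end{align*}

\paragraph{Step 2: the case $\mu_g=1-W_g$.} By Eq.~\eqref{eq:H}, the right side of Eq.~\eqref{eq:goal} is at least $e_g-z-z/2$, which is at least its left side.

\paragraph{Step 3: the case $\mu_g<1-W_g$.} Now Eq.~\eqref{eq:mu} holds with equality. Scale so that $e_g=1$, and write $u=e_{g+1}$. Then $1/3<u<1$. Since $W_g\ge1/4$,
\[
\mu_g=\frac{3W_g(1-u)}{3u-1}\ \ge\ \bar\mu:=\frac{3(1-u)}{4(3u-1)} .
\]
Also, Eq.~\eqref{eq:H} and $H_g\ge0$ give $H_g(z)\ge(1-3z)^+/4$ on $[0,1]$. So it suffices to show that
\[
D(z):=\bar\mu(1-z)+\frac{(1-3z)^+}4-1+\max\{u,z\}+\frac z2
\]
is nonnegative on $[0,1]$. The function $D$ is linear between consecutive points of $0<1/3<u<1$, and at these points
\[
D(0)=\frac{6u^2-8u+3}{2(3u-1)},\qquad D(1/3)=\frac{(3u-2)^2}{3(3u-1)},\qquad D(u)=\frac{21u^2-24u+7}{4(3u-1)},\qquad D(1)=\frac12 .
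\]
The first and third numerators have discriminants $-8$ and $-12$. Hence all four values are nonnegative.
\end{proof}

\begin{corollary}[restatement of Theorem~\ref{thm:main}]
Every instance of matroid median satisfies $\opt\le\frac52\lp$. A solution of cost at most $(5/2+\eps)\cdot\lp$ can be found with $\widetilde O(k^2n^2/\eps)$ arithmetic operations and independence queries.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:bounded}, we may apply Lemma~\ref{lem:increment} with $\Gamma=5/2$. By Section~\ref{sec:algorithm}, each iteration takes $\widetilde O(n^2)$ operations and queries.
\end{proof}

\section{Applications}\label{sec:applications}
We record two consequences. The reductions follow Swamy~\cite{Swa16}.

\paragraph{Mobile facility location.} Servers and weighted clients lie in a finite metric space. Moving server $a$ to a point $x$ has an arbitrary nonnegative cost, and leaving it in place is free. The goal is to minimize the movement cost plus the weighted distance from the clients to the servers. A factor of $3+\eps$ was known when the movement cost of each server is proportional to the distance it travels~\cite{AFS13}. The general case had the factor of matroid median.

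\paragraph{Data placement.} Caches and clients lie in a metric space. Cache $a$ can store $u_a$ objects of unit size, and each pair of a cache and an object has a storage cost. Each client requests one object, and pays its weight times the distance to the nearest cache that stores it. The goal is to minimize the total storage and access cost~\cite{BRS08}.

\begin{corollary}
Mobile facility location and data placement have deterministic polynomial time $(5/2+\eps)$-approximation algorithms.
\end{corollary}
\begin{proof}
For the first problem, create a facility $(a,x)$ at $x$ whose opening cost is the cost of moving $a$ to $x$. Use the partition matroid that allows one facility per server. Every movement plan gives an independent set of the same cost. Conversely, every independent set gives a plan of no larger cost, in which the unused servers stay in place.

For the second problem, scale all data to integers, and let $\Lambda$ be an integer greater than four times an upper bound on the cost of a feasible placement. On pairs of a point and an object, let the distance between $(x,o)$ and $(x',o')$ be $d(x,x')$ if $o=o'$, and $d(x,x')+\Lambda$ otherwise. Pair each client with its object. Create a facility for each pair of a cache and an object, with the storage cost as its opening cost, and allow $u_a$ facilities for cache $a$. The solutions of cost less than $\Lambda$ are exactly the feasible placements, with the same costs. If a feasible placement exists, the output of Theorem~\ref{thm:main} is such a solution.
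\end{proof}

\appendix
\section{Matroid Clustering with the $\ell_p$ Norm Cost}\label{sec:general}
Fix an integer $p\ge2$ and consider the objective $f(S)+\sum_j w_j\,d(j,S)^p$. The relaxation now has $d(i,j)^p$ in place of $d(i,j)$.

For a parameter $\gamma>1$, we run Algorithm~\ref{alg:search} with the sum in Definition~\ref{def:critical} replaced by
\[
\sum_{j\in C}w_j\big(\min\{r,d(j,S)\}^p-\gamma^pd(i,j)^p\big)^+ .
\]
The reach is defined as before. The bids and the charges become
\[
b(i,j)=\big(t(j)^p-\gamma^pd(i,j)^p\big)^+,\qquad c_j=t^T(j)^p+\sum_{s\in S^T}b^{\tau(s)}(s,j),
\]
and we use $d(i,j)^p$ in the definition of bounded charges. Claim~\ref{clm:critical} and Section~\ref{sec:matroid} are unchanged. Lemmas~\ref{lem:run} and~\ref{lem:increment} do not use the triangle inequality, so they hold with every distance and reach replaced by its $p$-th power.

\begin{lemma}\label{lem:general}
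Suppose that $\gamma\ge2+\sqrt5$, or that $p=2$ and $\gamma\ge2+\sqrt2$. Then the charges are $\gamma^p$-bounded at every iteration $T$.
\end{lemma}
\begin{proof}
Define $\tau_j$, $\ell_j$ and $s_1,\dots,s_m$ as in the proof of Claim~\ref{clm:client}, so that E-2 still holds. The payment to $s_1$ is now $t^{\tau_j}(j)^p-\gamma^p\ell_j^p$. For $a\ge2$, the payment to $s_a$ is at most $d(j,s_{a-1})^p-d(j,s_a)^p$, and $t^T(j)^p\le d(j,s_m)^p$. Adding these bounds, and noting that the first payment is positive, we get
\begin{equation}\label{eq:general-client}
c_j\le t^{\tau_j}(j)^p-(\gamma^p-1)\ell_j^p\qquad\text{and}\qquad \gamma\,\ell_j\le t^{\tau_j}(j).
\end{equation}
Both inequalities also hold for a client that makes no positive payment.

Fix a facility $i$ and write $d_j=d(i,j)$. Let $J=\{j\in C: c_j>\gamma^pd_j^p\}$, which we may assume is nonempty. Choose $h\in J$ with the smallest $\tau_h$, and put $\tau=\tau_h$ and $R=t^\tau(h)$. By Eq.~\eqref{eq:general-client},
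\begin{equation}\label{eq:general-first}
(\gamma^p-1)\ell_h^p+\gamma^pd_h^p\le R^p\qquad\text{and}\qquad \gamma\,\ell_h\le R .
\end{equation}
We first deduce that
\begin{equation}\label{eq:general-key}
(\gamma+1)\ell_h+2\gamma\, d_h\le(\gamma-1)R .
\end{equation}
Both $\ell_h$ and $d_h$ are at most $R/\gamma$, so the left side is at most $(3+1/\gamma)R$. This is at most $(\gamma-1)R$ when $\gamma\ge2+\sqrt5$. When $p=2$, Eq.~\eqref{eq:general-first} and the Cauchy--Schwarz inequality give
\[
\big((\gamma+1)\ell_h+2\gamma d_h\big)^2\le\Big(\frac{\gamma+1}{\gamma-1}+4\Big)R^2 .
\]
The coefficient on the right decreases in $\gamma$ and equals $3+2\sqrt2=(\gamma-1)^2$ at $\gamma=2+\sqrt2$. This proves Eq.~\eqref{eq:general-key} in both cases.

Next, we show that $c_j\le t^\tau(j)^p$ for every $j\in J$. If $\tau_j=\tau$, this follows from Eq.~\eqref{eq:general-client}. Otherwise $\tau_j>\tau$. Let $z=t^{\tau_j}(j)$, so that $c_j\le z^p$ and hence $d_j\le z/\gamma$. By C-1, and by E-2 for the client $h$, we have $z\le\ell_h+d_h+d_j$. Thus $z\le\frac{\gamma}{\gamma-1}(\ell_h+d_h)$, and Eq.~\eqref{eq:general-key} gives
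\[
z+d_j+d_h\le\frac{\gamma+1}{\gamma}z+d_h\le\frac{(\gamma+1)\ell_h+2\gamma d_h}{\gamma-1}\le R .
\]
By C-1 again, $t^\tau(j)\ge R-d_h-d_j\ge z$, as claimed.

Finally, by C-2 and Lemma~\ref{lem:swap},
\[
\sum_{j\in J}w_j(c_j-\gamma^pd_j^p)\le\sum_{j\in J}w_j\,b^\tau(i,j)\le q^\tau(i)\le q^T(i).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:general}
For every fixed integer $p\ge2$ and every $\eps\in(0,1)$, the objective $f(S)+\sum_jw_j\,d(j,S)^p$ can be approximated over the independent sets of a matroid within a factor of $(2+\sqrt5)^p+\eps$, in deterministic polynomial time. For $p=2$, the factor is $6+4\sqrt2+\eps$. Both guarantees hold against the natural relaxation.
\end{theorem}
\begin{proof}
Choose $\gamma$ as in Lemma~\ref{lem:general} so that $\gamma^p$ is rational and within $\eps/2$ of its smallest permitted value. Apply Lemma~\ref{lem:increment} with $\Gamma=\gamma^p$ and accuracy $\eps/2$. The algorithm only needs to compare the numbers $r(i)^p$, and these are solutions of linear equations with rational coefficients.
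\end{proof}

\begin{corollary}[$\ell_p$ norm cost]
For every fixed integer $p\ge2$, the cost $(\sum_jw_j\,d(j,S)^p)^{1/p}$ has a polynomial time $(2+\sqrt5+\eps)$-approximation under any matroid constraint.
\end{corollary}
\begin{proof}
Set all opening costs to zero in Theorem~\ref{thm:general} and take $p$-th roots.
\end{proof}

\end{document}
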